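# The critical contact process dies out on every transitive graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical contact process dies out on every infinite, connected, locally finite, vertex-transitive graph, and that the critical value is continuous under local convergence of such graphs. For long-range processes on ℤ^d and on infinite finitely generated groups, we prove the truncation property, continuity of the survival probability and extinction at criticality. The rates need only be summable, with no assumption of symmetry or regular decay. We also solve the truncation problem for non-summable rates in every dimension. All these results follow from one finite-size criterion whose constants do not depend on the large-scale geometry.

## 1. Introduction

### 1.1 Setting

Let $V$ be a countably infinite set with origin $o$. Let $\Gamma$ be a transitive group of permutations of $V$ whose point stabilisers have finite orbits. The main examples are a countable group acting on itself, and the automorphism group of a connected, locally finite, transitive graph.

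A *kernel* is a $\Gamma$-invariant function $a:V\times V\to[0,\infty)$ that vanishes on the diagonal. Write $|a|=\sum_y|a(o,y)|$. When $|a|<\infty$, the contact process $(\xi_t)$ is the Markov process on finite subsets of $V$ in which each infected site $x$ recovers at rate $1$ and infects $y$ at rate $a(x,y)$. Let $\mathbb P^B$ be its law from the initial set $B$, and let $\tau$ be its extinction time. Put
$$\theta(a)=\mathbb P^o(\tau=\infty),\qquad \lambda_c(a)=\inf\{\lambda>0:\theta(\lambda a)>0\}.$$
For a graph $G$, we write $\lambda_c(G)$ for the critical value of its adjacency kernel.

The *truncations* of $a$ are the kernels $a^{(k)}=a1_{E_k}$, where $E_k\uparrow V\times V$ are invariant sets of finite out-degree. On $\mathbb Z^d$ one takes $E_k=\{(x,y):\|x-y\|\le k\}$.

A *skeleton* is an invariant set $E$ of directed edges, of finite out-degree, along which infinitely many sites can be reached from $o$. It is a finite union of $\Gamma$-orbits, so its in-degree is finite too. A kernel is *nondegenerate* if it is positive on some skeleton. This includes:

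- the adjacency kernel of any infinite, connected, locally finite, transitive graph;
- every nonzero kernel on $\mathbb Z^d$;
- every kernel on a group whose support has a finite subset generating an infinite subgroup.

For a summable nondegenerate kernel, $0<\lambda_c<\infty$. This follows from the usual comparisons with a branching process and with the one-sided contact process on a ray.

### 1.2 Previous results

Extinction at criticality was known in the following cases.

- On $\mathbb Z^d$, Bezuidenhout and Grimmett [9] proved it for nearest-neighbour rates, and Bezuidenhout and Gray [8] for finite-range rates.
- It holds on regular trees [17]. Swart [19] proved it on nonamenable groups, under an irreducibility condition.
- Bethuelsen and Namugera [7], building on [14], proved it on $\mathbb Z^d$ together with truncation and continuity. They require either a symmetric kernel with $a(o,y)\asymp\|y\|^{-\alpha}$ and $\alpha>d$, or $a(o,y)=O(\|y\|^{-\alpha})$ with $\alpha>2d+1$.

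In November 2026, Campailla and Swart [10] recorded the problem on general groups as open. The question of locality is raised in [7, Section 2].

For non-summable rates, a surviving truncation was known to exist for rates along the coordinate axes when $d\ge2$ [12], and for rates that do not tend to zero [3].

For unoriented percolation, locality was proved in [11] and non-summable truncation for $d\ge2$ in [15]. See [13] for the recent proof that $\theta(p_c)=0$. We use none of these percolation results.

### 1.3 New results

**Theorem 1.** *Let $a$ be summable and nondegenerate. Then $\theta(a')\to\theta(a)$ as $|a'-a|\to0$. In particular:*

1. *the critical process dies out: $\theta(\lambda_c(a)\,a)=0$;*
2. *the truncation property holds: $\theta(a^{(k)})\uparrow\theta(a)$.*

Nondegeneracy is exactly the right hypothesis for (2). Every truncation of a degenerate kernel confines the infection to a finite set, although the kernel itself can survive, as on the hierarchical group [4]. We make no claim about (1) for degenerate kernels.

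**Theorem 2 (Locality).** *Let $G_n$ and $G$ be infinite, connected, locally finite, transitive graphs. Suppose that for each $R$, the rooted balls of radius $R$ in $G_n$ and $G$ are isomorphic for all large $n$. Then $\lambda_c(G_n)\to\lambda_c(G)$.*

**Theorem 3 (Non-summable truncation).** *If $a$ is nondegenerate and $|a|=\infty$, then $\lambda_c(a^{(k)})\to0$. This applies to every non-summable kernel on $\mathbb Z^d$, $d\ge1$.*

To state the underlying criterion, let $M$ be a positive integer and $E$ a skeleton. Call $(a,E)$ *$M$-controlled* if $|a|\le M$, $a\ge1/M$ on $E$, and the in- and out-degrees of $E$ are at most $M$. Let $A(x)$ be the set of sites reachable from $x$ in at most $M$ steps along $E$, and put $A(B)=\bigcup_{x\in B}A(x)$. Define
$$\varepsilon(T)=\frac1T\,\mathbb E^o[\tau;\ \tau\le T].$$
For any fixed kernel, $\varepsilon(T)\to0$ by dominated convergence.

**Theorem 4 (Finite-size criterion).** *For each $\vartheta\in(0,1/2)$ there is $\eta=\eta(\vartheta)>0$, and for each $M$ there is $\varepsilon_0=\varepsilon_0(\vartheta,M)>0$, with the following property. Let $(a,E)$ be $M$-controlled, on any $(V,\Gamma)$. Suppose that for some $T\ge1/\varepsilon_0$,*
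$$\mathbb P^o(\tau>T)>2\vartheta,\qquad \mathbb P^{A(o)}(\tau\le T)<\eta/2,\qquad \varepsilon(T)<\varepsilon_0. \tag{1}$$
*Then $\theta(a)>0$.*

### 1.4 Idea of the proof

We show that if extinction is rare at time scale $T$, then it is rarer at scale $2T$.

There are no boxes or directions in which to steer the infection, so we let the process choose a geometry. We embed $V$ equivariantly in $\ell^2(V)$ so that the radius $L$ of the infected cloud after a time $S\approx T/N$ is nearly minimal among nearby embeddings. If no such embedding exists, the process grows exponentially and survives.

Minimality forces the cloud to spread over distance $12L$ within $N$ periods. Two parts of the infection that far apart can be confined to disjoint space-time regions, where they fail independently. This reduces the extinction rate.

Several ingredients are borrowed. Restart arguments are classical, and our use of Harris' inequality descends from [9]. Lemma 3 is due to Swart [19]. Lemma 4 is a form of the van den Berg–Kahn inequality [5, 6]. The halving argument in Section 3.2 adapts a standard construction of isometric actions without almost fixed points; see [18].

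## 2. Tools

We use the usual graphical representation, with recovery marks of rate $1$ and arrows of rates $a(x,y)$, and its filtration $(\mathcal F_t)$. The total number of infections is dominated by a Yule process, so $\mathbb E^B|\xi_t|\le|B|e^{|a|t}$. We record three standard facts.

First, the laws of $(\xi_t)_{t\le T}$ under two kernels $a,a'$ satisfy
$$d_{\rm TV}\le|a-a'|\,|B|\,Te^{|a|T}. \tag{2}$$

Second, in one unit of time a site has a recovery mark and sends no arrow with probability at least $e^{-|a|}/2$. Hence
$$\mathbb P^B(0<|\xi_s|\le K)\le(2e^{|a|})^K\,\mathbb P^B(s<\tau\le s+1). \tag{3}$$

Third, let $U\subset V\times[s,t]$ and start the process from a finite set at time $s$. The process *restricted to $U$* uses only infection paths contained in $U$. The unrestricted process *stays in $U$* if all its infected space-time points up to time $t$ lie in $U$. Then
$$\mathbb P(\text{restricted process is empty at }t)\;\mathbb P(\xi\text{ stays in }U)\le\mathbb P(\xi_t=\emptyset). \tag{4}$$
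Indeed, the two events on the left are decreasing and together imply $\xi_t=\emptyset$. So (4) follows from Harris' inequality for Poisson processes [16, Chapter 20].

**Lemma 1 (Restart).** *If $\mathbb P^o(\tau>T)\ge\vartheta$, then for every finite $B$ and $0<s<T$,*
$$\mathbb P^B(s<\tau\le T)\le\frac{T\varepsilon(T)}{\vartheta s}.$$

*Proof.* Follow the descendants of one infected site until they die out. Then choose a currently infected site, or $o$ if there is none, and repeat. The lifetimes $\tau_1,\tau_2,\dots$ of these trials are independent copies of $\tau$ under $\mathbb P^o$.

Let $\nu$ be the first index with $\tau_\nu>T$. If $\tau\le T$, then trial $\nu$ starts no earlier than $\tau$. Thus
$$\mathbb E^B[\tau;\tau\le T]\le\mathbb E\sum_{i<\nu}\tau_i=\frac{\mathbb E^o[\tau;\tau\le T]}{\mathbb P^o(\tau>T)}.$$
Apply Markov's inequality. ∎

**Lemma 2 (Planting seeds).** *There is $\rho=\rho(M)>0$ such that the following holds for every $M$-controlled $(a,E)$. Let $\mathcal G$ contain each site independently with probability $\rho$. Then, under $\mathbb P^B$, the set $\xi_1$ stochastically dominates $A(B\cap\mathcal G)$.*

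*Proof.* Consider the following independent basic events:

- for each site, that it has no recovery mark in $[0,1]$;
- for each $e\in E$ and $1\le j\le M$, that $e$ carries an arrow during $((j-1)/M,j/M]$.

Each has probability at least some $p_0(M)>0$. Say that $x$ *needs* the basic events of all sites and edges inside $A(x)$. If they all occur, then $x$ infects all of $A(x)$ at time $1$.

For some $n_0(M)$, each site needs at most $n_0$ events and each event is needed by at most $n_0$ sites. Give each pair (site, needed event) an independent coin with success probability $p_0/n_0$. We can couple so that a basic event occurs whenever one of its coins succeeds. The sites whose coins all succeed form a Bernoulli set of density at least $\rho=(p_0/n_0)^{n_0}$. ∎

**Lemma 3.** *If $\mu(t)=\mathbb E^o|\xi_t|$ satisfies $\limsup t^{-1}\log\mu(t)>0$, then $\theta(a)>0$.*

*Proof.* By submultiplicativity, $r=\lim t^{-1}\log\mu(t)\in(0,|a|]$ exists. So $\mu(s)\le Ce^{5rs/4}$. Since $\mu(t)e^{-3rt/4}\to\infty$, there are arbitrarily large $t$ with $\mu(t-s)\le e^{-3rs/4}\mu(t)$ for all $s\in[0,t]$.

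The martingale $s\mapsto\mathbb E[|\xi_t|\mid\mathcal F_s]$ has finite variation and jumps at rate at most $(1+|a|)|\xi_s|$. By additivity, its jumps have size at most $\mu(t-s)$. For the times $t$ above,
$$\operatorname{Var}|\xi_t|\le(1+|a|)\int_0^t\mu(s)\mu(t-s)^2\,ds\le C'\mu(t)^2.$$
Hence $\mathbb P^o(\tau>t)\ge1/(1+C')$. ∎

Call a finite random set $X\subset V$ *regular* if $q(W)=\mathbb P(X\cap W=\emptyset)$ satisfies
$$q(W)q(W')\le q(W\cup W')\,q(W\cap W')\qquad\text{for all }W,W'\subset V.$$
A regular set satisfies, in particular,
$$\mathbb P(X\subset Q)\,\mathbb P(X\subset Q')\le\mathbb P(X\subset Q\cap Q'). \tag{5}$$

**Lemma 4.** *Deterministic sets are regular. Regularity is preserved by the map $X\mapsto A(X)$, by independent thinning, and by running the contact process for a fixed time.*

*Proof.* The first claim is immediate. Next, let $X$ be a regular subset of a fixed finite set $\Lambda$. Open directed edges, including loops, independently with arbitrary probabilities. Let $X'$ be the set of endpoints of open edges starting in $X$.

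Let $I(W)$ be the set of sites of $\Lambda$ with an open edge into $W$. Then $\mathbb P(X'\cap W=\emptyset)=\mathbb E\,q(I(W))$. The sets
$$I_0=I(W\cap W'),\qquad I_1=I(W\setminus W'),\qquad I_2=I(W'\setminus W)$$
are independent, and $I_0$ has a product law. Regularity and monotonicity of $q$ give, for all $F,F'\subset\Lambda$,
$$q(F\cup I_1)\,q(F'\cup I_2)\le q(F\cup F'\cup I_1\cup I_2)\,q(F\cap F').$$
Writing $\mathbb E_0$ for the average over $I_0$, the four functions theorem [1] yields
$$\mathbb E_0q(I_0\cup I_1)\;\mathbb E_0q(I_0\cup I_2)\le\mathbb E_0q(I_0\cup I_1\cup I_2)\;\mathbb E_0q(I_0).$$
Averaging over $I_1$ and $I_2$ shows that $X'$ is regular.

Expansion and thinning are steps of this type. The contact process on a finite set is a limit of compositions of such steps, by discretising time. Finally, regularity passes to limits in total variation, so we may let $\Lambda\uparrow V$. ∎

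Let $\mathcal H=\ell^2(V)$. Write $\mathbb B(z,r)$ for its open balls, so that $\mathbb B(z,0)=\emptyset$.

**Lemma 5 (Two distant points).** *Let $X$ be regular, $w:V\to\mathcal H$, $r>0$ and $p\in(0,1]$. Suppose that $\mathbb P(w(X)\subset\mathbb B(z,r))\le p$ for all $z$. Then*
$$\mathbb P\big(\text{no }x,y\in X\text{ have }\|w(x)-w(y)\|\ge r\big)\le p\Big(1+\log\frac1p\Big).$$
*The right side is at most $2\sqrt p$, and also at most $1-(1-p)^2/2$.*

*Proof.* Enumerate $V=\{y_1,y_2,\dots\}$. Put $Y_i=\{y_1,\dots,y_i\}$, $q_i=q(Y_i)$ and $W_i=\{y:\|w(y)-w(y_i)\|\ge r\}$. Then $y_i\notin W_i$ and $q(W_i)\le p$.

Consider the event that $y_i$ is the first point of $X$ and $X$ misses $W_i$. When $q_{i-1}>0$, regularity bounds its probability by
$$q(Y_{i-1}\cup W_i)-q(Y_i\cup W_i)\le q(Y_{i-1}\cup W_i)\Big(1-\frac{q_i}{q_{i-1}}\Big)\le\int_{q_i}^{q_{i-1}}\min(1,p/s)\,ds.$$
When $q_{i-1}=0$, its probability is zero. Also $\mathbb P(X=\emptyset)=\lim q_i\le p$. Summing gives the bound $\int_0^1\min(1,p/s)\,ds=p(1+\log(1/p))$. The last two estimates are elementary. ∎

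The group $\Gamma$ acts isometrically on $\mathcal H$ by $(\gamma v)(u)=v(\gamma^{-1}u)$. Let $\mathcal W$ be the set of *equivariant* maps $w:V\to\mathcal H$, meaning that $w(\gamma x)=\gamma w(x)$. Define
$$\|w\|=\|w(o)\|,\qquad \nabla(w)=\max_{(x,y)\in E}\|w(x)-w(y)\|,\qquad \operatorname{dist}(w,w')=\inf_{x,y}\|w(x)-w'(y)\|.$$
By transitivity, $x$ may be fixed arbitrarily in the last infimum. So $\operatorname{dist}$ satisfies the triangle inequality.

**Lemma 6.** *For $w\in\mathcal W$ and every integer $k\ge1$,*
$$\|w(o)\|_\infty\le k^{-1/2}\|w\|+k\nabla(w).$$

*Proof.* Let $v=w(o)$ and $\Sigma=\{\sigma\in\Gamma:\sigma o=o\text{ or }(o,\sigma o)\in E\}$. For $\sigma\in\Sigma$ we have $\|\sigma v-v\|\le\nabla(w)$. Hence $|v(\sigma u)-v(u)|\le\nabla(w)$ for every site $u$.

The set $\Sigma^jo$ consists of the sites reachable from $o$ in at most $j$ steps. Thus $\bigcup_j\Sigma^jo$ is infinite. It follows that $\bigcup_j\Sigma^ju$ is infinite for every $u$. Otherwise $\bigcup_j\Sigma^j$ would lie in finitely many left cosets of the stabiliser $\Gamma_u$, which is impossible because $\Gamma_uo$ is finite.

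The sets $\Sigma^ju$ therefore cannot stabilise at a finite set, so $|\Sigma^ku|>k$. Some $u'\in\Sigma^ku$ then has $|v(u')|\le k^{-1/2}\|v\|$, and $|v(u)-v(u')|\le k\nabla(w)$. ∎

Finally, a nonempty bounded set $Z\subset\mathcal H$ lies in a unique smallest closed ball. Its centre, the *circumcentre*, is within $\operatorname{diam}Z$ of every point of $Z$. If a family of such sets satisfies $Z(\gamma x)=\gamma Z(x)$, then their circumcentres define an element of $\mathcal W$.

## 3. Proof of the finite-size criterion

Fix $\vartheta$, and set
$$c=\vartheta^2/32,\qquad \kappa=10^{-3},\qquad J=96^2.$$
For a positive integer $m$, put
$$N=Jm,\qquad \delta=(1-c)^m,\qquad \eta=\frac{\delta}{2N},\qquad \beta=4\delta^{2^{-J-1}}+4\eta+2(1-\vartheta/4)^N.$$
Both $\eta$ and $\beta$ decay exponentially in $m$. Fix $m=m(\vartheta)$ so large that
$$2\eta<c^2\kappa^2/4,\qquad 256N^2\beta/\vartheta\le1/8. \tag{6}$$

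**Proposition 7 (Doubling the time).** *For each $M$ there is $\varepsilon_0>0$ with the following property. Suppose that $(a,E)$ is $M$-controlled, $\theta(a)=0$, $T\ge1/\varepsilon_0$, and*
$$\mathbb P^o(\tau>T)\ge\vartheta,\qquad \mathbb P^{A(o)}(\tau\le T)\le\eta,\qquad \varepsilon(T)\le\varepsilon_0.$$
*Then $\mathbb P^B(T<\tau\le2T)\le\varepsilon(T)/4$ for every finite $B$.*

*Proof of Theorem 4 from Proposition 7.* We may assume $\varepsilon_0\le\min(\vartheta,\eta/2)$. Suppose that (1) holds and $\theta(a)=0$. The proposition gives
$$\varepsilon(2T)\le\tfrac12\varepsilon(T)+\mathbb P^o(T<\tau\le2T)\le\tfrac34\varepsilon(T).$$
Apply it successively at times $2^jT$. From any initial set, the total extinction probability added in these steps is at most $\frac14\sum_j(3/4)^j\varepsilon_0=\varepsilon_0$. So the hypotheses persist for every $j$. This gives $\theta(a)\ge\vartheta$, a contradiction. ∎

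The rest of this section proves Proposition 7. Write $\varepsilon=\varepsilon(T)$. The symbol $o(1)$ denotes a bound that tends to zero with $\varepsilon_0$, for fixed $\vartheta$ and $M$, uniformly in everything else. We take $\varepsilon_0$ sufficiently small throughout.

Define $S$ by $T=(N+2)(S+1)$. Then $S\ge2$ and $T\le4NS$. By Lemma 1,
$$\mathbb P^B(S/4<\tau\le T)\le16N\varepsilon/\vartheta\qquad\text{for every finite }B. \tag{7}$$
Let $\mathcal G$ be the Bernoulli set of Lemma 2, independent of the process. By (3) and (7), for each fixed $K$, all finite $B$ and all $s\in[S/4,S]$,
$$\mathbb P^B(0<|\xi_s|\le K)=o(1),\qquad \mathbb P^B(\xi_s\ne\emptyset,\ \xi_s\cap\mathcal G=\emptyset)=o(1). \tag{8}$$
The second estimate follows from the first, since a set of more than $K$ sites misses $\mathcal G$ with probability at most $(1-\rho)^K$.

### 3.1 The seed chain

Define a Markov chain $(\Xi_n)$ on finite sets as follows. Given $\Xi_n$, run the contact process from $A(\Xi_n)$ for time $S$. Then keep each infected site independently with probability $\rho$. The result is $\Xi_{n+1}$.

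Write $\mathbf P^x$ for the law of this chain from $\{x\}$. The chain is monotone and $\Gamma$-invariant, and each $\Xi_n$ is regular by Lemma 4. By Lemma 2,
$$\text{started from }A(\Xi_0),\text{ the set }\xi_{n(S+1)}\text{ stochastically dominates }A(\Xi_n). \tag{9}$$
We also have
$$\mathbf P^o(\Xi_1=\emptyset)\le2\eta,\qquad \mathbf P^o(\Xi_1\supset A(x)\text{ for some }x)\ge\tfrac12. \tag{10}$$

The first bound follows from (8). For the second, (8) gives $\mathbb P^{A(o)}(|\xi_{S-1}|>K)\ge1-\eta-o(1)$. Among $K$ sites one can choose at least $K/C(M)$ whose sets $A(x)$ are disjoint. Under the coupling of Lemma 2, each of these sets is planted and then kept in full with probability $\rho^{1+|A(o)|}$, independently of the others. It suffices to take $K=K(M)$ large.

### 3.2 Choosing the geometry

For $w\in\mathcal W$, define
$$L(w)=\inf\big\{r>0:\ \mathbf P^o(w(\Xi_1)\subset\mathbb B(z,r))\ge1-c\text{ for some }z\big\}.$$
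This is finite, and it is unchanged if $o$ is replaced by another site. The second bound in (10) gives
$$L(w)\ge\nabla(w)/2. \tag{11}$$
By Lemma 6, $L(w)>0$ whenever $w\ne0$.

**Claim A.** *There is a nonzero $w\in\mathcal W$ with $L(w)\le\kappa\|w\|$.*

*Proof.* Suppose not. Put $p_n(x,u)=\mathbf P^x(u\in\Xi_n)$ and $\mu_n=\sum_up_n(o,u)$. The map $w(x)=\sqrt{p_n(x,\cdot)}$ belongs to $\mathcal W$, and $\|w\|^2=\mu_n$.

Apply Lemma 5 with $p=1-c$ and $r=\kappa\|w\|$. With probability at least $c^2/2$, the set $\Xi_1$ contains $x,y$ with $\|w(x)-w(y)\|^2\ge\kappa^2\mu_n$. Since $(\sqrt s-\sqrt t)^2\le|s-t|$, such a pair satisfies
$$\sum_u\max\big(p_n(x,u),p_n(y,u)\big)=\mu_n+\frac12\sum_u|p_n(x,u)-p_n(y,u)|\ge\Big(1+\frac{\kappa^2}2\Big)\mu_n.$$
Conditioning on $\Xi_1$ gives
$$\mu_{n+1}\ge(1-2\eta+c^2\kappa^2/4)\,\mu_n.$$
By (6), $\mu_n$ grows exponentially. By (9), $\mu_n\le|A(o)|\,\mathbb E^o|\xi_{n(S+1)}|$. Lemma 3 now contradicts $\theta(a)=0$. ∎

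**Claim B.** *There is $w_*\in\mathcal W$ with $L:=L(w_*)>0$ such that*
$$L(w)\ge L/2\quad\text{for all }w\in\mathcal W\text{ with }\operatorname{dist}(w,w_*)<100L. \tag{12}$$

*Proof.* By Claim A and scaling, choose $w_1$ with $\|w_1\|=1$ and $L(w_1)\le\kappa$. Given $w_i$, choose, if possible, $w_{i+1}$ with
$$\operatorname{dist}(w_{i+1},w_i)<100L(w_i),\qquad L(w_{i+1})<L(w_i)/2.$$
We can choose sites $x_i$ so that $\|w_{i+1}(x_{i+1})-w_i(x_i)\|<100L(w_i)$. These increments sum to at most $200\kappa=1/5$. Hence all the $\|w_i\|$ lie in $[4/5,6/5]$.

Suppose the construction never stops. Then $w_i(x_i)$ converges in $\mathcal H$ to a nonzero vector. However, (11) gives $\nabla(w_i)\to0$, and Lemma 6 then gives $\|w_i(x_i)\|_\infty\to0$. This is a contradiction. Take $w_*$ to be the last $w_i$. ∎

Consider the nonempty sets
$$Z(x)=\{z:\mathbf P^x(w_*(\Xi_1)\subset\mathbb B(z,2L))\ge1-c\}.$$
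Since $1-2c>2\eta$, any two of the balls in this definition intersect. Thus $\operatorname{diam}Z(x)\le4L$. Let $\bar w(x)$ be the circumcentre of $Z(x)$, and put
$$Q_x=\{u\in V:\|w_*(u)-\bar w(x)\|<6L\}.$$
Then $\bar w\in\mathcal W$, and
$$\mathbf P^x(\Xi_1\subset Q_x)\ge1-c,\qquad \operatorname{dist}(\bar w,w_*)\le6L. \tag{13}$$

Call $x$ and $y$ *separated* if $\|\bar w(x)-\bar w(y)\|\ge12L$. In that case $Q_x\cap Q_y=\emptyset$.

### 3.3 The seeds spread out

**Claim C.** $\mathbf P^o(\Xi_N\text{ contains no separated pair})\le4\delta^{2^{-J-1}}$.

*Proof.* For $0\le j\le J$, let $r_j=\sqrt j\,L/8$, so that $r_J=12L$. Put
$$\Phi_j=\sup\big\{\mathbf P^o(\bar w(\Xi_n)\subset\mathbb B(z,r_j)):\ jm\le n\le N,\ z\in\mathcal H\big\}.$$
By (10), $\Phi_0=\mathbf P^o(\Xi_N=\emptyset)\le2N\eta=\delta$. We will show that
$$\Phi_{j+1}\le\sqrt{\Phi_j}+2\delta. \tag{14}$$

Fix $j<J$. For $jm\le k\le N$, define
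$$Z_k(x)=\big\{z:\mathbf P^x(\bar w(\Xi_k)\subset\mathbb B(z,r_{j+1}))>\sqrt{\Phi_j}\big\}.$$
If $\|z-z'\|\ge L/4$, the parallelogram law gives
$$\mathbb B(z,r_{j+1})\cap\mathbb B(z',r_{j+1})\subset\mathbb B\Big(\frac{z+z'}2,r_j\Big).$$
By (5) and the definition of $\Phi_j$, such $z$ and $z'$ cannot both lie in $Z_k(x)$. Hence $\operatorname{diam}Z_k(x)\le L/4$.

We next show that, for all $y\in V$ and $z\in\mathcal H$,
$$\mathbf P^y\big(z\notin Z_k(x)\text{ for some }x\in\Xi_1\big)\ge c. \tag{15}$$
By equivariance, the sets $Z_k(x)$ are either all empty or all nonempty. If they are empty, (15) follows from (10).

Otherwise, let $w(x)$ be the circumcentre of $Z_k(x)$. Since $\mathbf P^x(\Xi_k=\emptyset)\le\Phi_j\le\sqrt{\Phi_j}$, every point of $Z_k(x)$ lies within $12L$ of $\bar w(V)$. Therefore
$$\operatorname{dist}(w,w_*)\le L/4+12L+6L<100L.$$
By (12), $L(w)\ge L/2$. So with probability at least $c$, some $x\in\Xi_1$ has $\|w(x)-z\|\ge L/3$. For this $x$ we have $z\notin Z_k(x)$, which proves (15).

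Now fix $z$ and $(j+1)m\le n\le N$. Let $\sigma$ be the first $i\in\{1,\dots,m\}$ at which some $x\in\Xi_i$ has $z\notin Z_{n-i}(x)$. Set $\sigma=\infty$ if there is no such $i$. By (15),
$$\mathbf P^o(\sigma=\infty)\le(1-c)^m+\mathbf P^o(\Xi_m=\emptyset)\le2\delta.$$
On $\{\sigma=i\}$, the Markov property and monotonicity bound the conditional probability of $\{\bar w(\Xi_n)\subset\mathbb B(z,r_{j+1})\}$ by $\sqrt{\Phi_j}$. This proves (14).

By induction, $\Phi_j\le4\delta^{2^{-j}}$. Apply Lemma 5 to $\Xi_N$ and $\bar w$, with $r=12L$ and $p=\Phi_J$. ∎

### 3.4 Separated seeds fail independently

Call a finite set *good* if it contains $A(x)\cup A(y)$ for some separated $x,y$. Put $h=128N^2\varepsilon/\vartheta$.

**Claim D.** *If $B$ is good, then*
$$\mathbb P^B(S/2<\tau\le3S/4)\le h^2+\big(4\eta+2(1-\vartheta/4)^N\big)\frac{16N\varepsilon}{\vartheta}.$$

*Proof.* **Disjoint regions.** Let $x,y$ be the separated pair. For $v\in V$ and $0\le t\le3S/4$, define
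$$f_x(v,t)=\mathbb P^v(\xi_{S-t}\cap\mathcal G\not\subset Q_x).$$
This is continuous in $t$. Define the space-time regions
$$U_x=\{f_x<\vartheta/4\},\qquad U'_x=\{f_x<\vartheta^2/16\}\subset U_x,$$
and likewise for $y$. Since $Q_x\cap Q_y=\emptyset$, (8) gives
$$f_x(v,t)+f_y(v,t)\ge\mathbb P^v(\xi_{S-t}\cap\mathcal G\ne\emptyset)\ge\vartheta-o(1)\ge\vartheta/2.$$
Thus $U_x\cap U_y=\emptyset$.

If a process infects a point where $f_x\ge b$, then its conditional probability of $\{\xi_S\cap\mathcal G\not\subset Q_x\}$ is at least $b$. Applying the strong Markov property at the first such time gives two bounds.

- **(i)** By (13), the process started from $A(x)$ at time $0$ leaves $U'_x$ with probability at most $c/(\vartheta^2/16)=1/2$.
- **(ii)** The process started from a single point of $U'_x$ leaves $U_x$ with probability at most $(\vartheta^2/16)/(\vartheta/4)=\vartheta/4$.

**Reaching a safe state inside $U_x$.** Let $\zeta^x$ be the process started from $A(x)$ and restricted to $U_x$. Let $H(F,t)$ be the probability that the process restricted to $U_x$, started from $F$ at time $t$, is empty at time $3S/4$.

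Put $\Delta=S/(4N)$ and $t_i=i\Delta$. Let $R_x$ be the event that $H(\zeta^x_{t_i},t_i)\le h$ for some $1\le i\le N$. Then $R_x\in\mathcal F_{S/4}$. The Markov property at the first such $t_i$ gives
$$\mathbb P(R_x,\ \zeta^x_{3S/4}=\emptyset)\le h. \tag{16}$$
We claim that
$$\mathbb P(R_x^c)\le2\eta+(1-\vartheta/4)^N. \tag{17}$$

By (i) and (4), the process from $A(x)$ restricted to $U'_x$ survives to time $3S/4$ with probability at least $1-2\eta$. On this event, each $\zeta^x_{t_i}$ contains a site $v$ with $(v,t_i)\in U'_x$.

For $0\le i<N$, condition on $\mathcal F_{t_i}$ and suppose that such a site $v$ exists. Let $F$ be the set of its unrestricted descendants at time $t_{i+1}$. The following estimates hold conditionally on $\mathcal F_{t_i}$.

- $\mathbb P(F\ne\emptyset)\ge\vartheta$.
- Let $X$ be the conditional probability, given $\mathcal F_{t_{i+1}}$, that the descendants of $(v,t_i)$ leave $U_x$ during $[t_i,3S/4]$. By (ii), $\mathbb P(X>1/2)\le\vartheta/2$.
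- Let $Y=1_{\{F\ne\emptyset\}}\mathbb P^F(\tau\le S)$. Then $\mathbb EY=\mathbb P^o(\Delta<\tau\le\Delta+S)\le T\varepsilon/\Delta\le16N^2\varepsilon$. Hence $\mathbb P(Y>h/2)\le\vartheta/4$.

So with conditional probability at least $\vartheta/4$, we have $F\ne\emptyset$, $X\le1/2$ and $Y\le h/2$. In that case the descendants have not left $U_x$ by time $t_{i+1}$, so $F\subset\zeta^x_{t_{i+1}}$. By (4),
$$H(\zeta^x_{t_{i+1}},t_{i+1})\le H(F,t_{i+1})\le2Y\le h.$$
Repeating this for $i=0,\dots,N-1$ proves (17).

**Combining the two regions.** The processes $\zeta^x$ and $\zeta^y$ use disjoint parts of the graphical representation, so they are independent. Both are contained in the process started from $B$. By (16),
$$\mathbb P^B(R_x\cap R_y,\ \tau\le3S/4)\le h^2.$$
The complement of $R_x\cap R_y$ belongs to $\mathcal F_{S/4}$. By (7), the conditional probability of $\{S/2<\tau\le3S/4\}$ given $\mathcal F_{S/4}$ is at most $16N\varepsilon/\vartheta$. Together with (17), this proves the claim. ∎

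### 3.5 End of the proof of Proposition 7

Let $B$ be any finite set, and put $t_*=(N+1)(S+1)$. Given $\xi_S$, Lemma 2 and (9) show that $\xi_{t_*}$ dominates $A(\Xi_N)$, where $\Xi_0=\xi_S\cap\mathcal G$. Being good is an increasing property. So (8) and Claim C give
$$\mathbb P^B(\xi_{t_*}\text{ is nonempty and not good})\le\mathbb P^B(\xi_S\ne\emptyset,\ \xi_{t_*}\text{ is not good})\le4\delta^{2^{-J-1}}+o(1).$$
Condition on $\xi_{t_*}$. Use Claim D when it is good, and (7) otherwise. For $t=t_*+S/2$ we obtain
$$\mathbb P^B(t<\tau\le t+S/4)\le h^2+(\beta+o(1))\frac{16N\varepsilon}{\vartheta}.$$

This bound is uniform in $B$. By the Markov property, it therefore holds for every larger $t$, and in particular for every $t\ge T$.

The interval $(T,2T]$ is covered by $16N$ intervals of length $S/4$. Since $h^2=o(1)\,\varepsilon$, (6) yields
$$\mathbb P^B(T<\tau\le2T)\le16Nh^2+\frac{256N^2(\beta+o(1))}{\vartheta}\,\varepsilon\le\Big(\frac18+o(1)\Big)\varepsilon\le\frac\varepsilon4.$$
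This proves Proposition 7, and hence Theorem 4. ∎

## 4. Proofs of the main theorems

### Proof of Theorem 1

By (2), $\theta=\inf_T\mathbb P^o(\tau>T)$ is upper semicontinuous. So we may assume $\theta(a)>0$.

**Choosing a seed.** By Lévy's zero–one law, $\mathbb P^{\xi_t}(\tau<\infty)\to0$ almost surely on survival. Given $s>0$, there is therefore a finite set $B$ with $\mathbb P^B(\tau<\infty)<s$ whose sites can all be reached from $o$ along edges of positive rate.

Take a skeleton on which $a$ is positive, and add the orbits of the finitely many edges needed to reach $B$. Call the result $E$. For large $M$, the pair $(a',E)$ is $M$-controlled for all $a'$ near $a$, and $B\subset A(o)$. Thus
$$\mathbb P^{A(o)}(\tau<\infty)<s. \tag{18}$$

**Survival is an open condition.** Take $\vartheta=\theta(a)/3$ and $s=\eta(\vartheta)/2$. Then (1) holds for $a$ at all sufficiently large $T$. Fix one such $T\ge1/\varepsilon_0$. By (2), the strict inequalities (1) also hold for all $a'$ near $a$. By Theorem 4, all these kernels survive.

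**Lower semicontinuity.** By openness, the kernel $b=\lambda a^{(k)}$ survives and is nondegenerate for some $\lambda<1$ and some $k$. Every kernel $a'$ sufficiently close to $a$ satisfies $a'\ge b$.

Given $s\in(0,1/2)$, apply (18) and Lemma 2 to $b$. They give $K$ such that the $b$-process survives with probability at least $1-2s$ from every set of more than $K$ sites. Hence, for $a'$ near $a$ and every $T$,
$$\theta(a')\ge(1-2s)\,\mathbb P^o_{a'}(|\xi_T|>K).$$
Let $a'\to a$, using (2). Then let $T\to\infty$, using (3), and finally let $s\to0$. This gives $\liminf_{a'\to a}\theta(a')\ge\theta(a)$, and continuity follows.

Statement (1) of the theorem follows by letting $\lambda\uparrow\lambda_c(a)$. Statement (2) follows from $|a-a^{(k)}|\to0$. ∎

### Proof of Theorem 2

Fix an infection rate $\lambda$. The graphs $G_n$ eventually have the same degree as $G$. Start the process from a ball of fixed radius. The number of infections by time $T$ is dominated by a Yule process that does not depend on $n$. Hence the law of $(|\xi_t|)_{t\le T}$ on $G_n$ converges in total variation to its law on $G$, and $\mathbb E|\xi_T|$ converges too.

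Suppose $\lambda>\lambda_c(G)$. On each graph, take all oriented edges as the skeleton. As in the proof of Theorem 1, choose $\vartheta$, $M$ and $T\ge1/\varepsilon_0$ so that (1) holds on $G$. Then (1) holds on $G_n$ for large $n$. The constants in Theorem 4 do not depend on the graph, so $\lambda_c(G_n)\le\lambda$.

Suppose $\lambda<\lambda_c(G)$. Aizenman and Jung [2] proved that on every transitive graph of bounded degree, $\mathbb E^o|\xi_t|$ decays exponentially when $\lambda<\lambda_c$. Choose $T$ with $\mathbb E^o|\xi_T|<1$ on $G$. The same inequality holds on $G_n$ for large $n$, and submultiplicativity then implies extinction. Thus $\lambda_c(G_n)\ge\lambda$. ∎

### Proof of Theorem 3

The hypotheses are unchanged when $a$ is multiplied by a positive constant. It therefore suffices to find one surviving truncation.

Choose a skeleton $E$ and $\alpha>0$ with $a\ge\alpha1_E$. For each $n$, the kernel $\min(a-\alpha1_E,1/n)$ is not summable. So there is a kernel $b_n$ of finite out-degree with
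$$b_n\le a-\alpha1_E,\qquad b_n\le1/n,\qquad |b_n|=2.$$
We show that $a_n=\alpha1_E+b_n$ survives for large $n$. This suffices, because some truncation of $a$ dominates $a_n$.

Consider the following branching system of colonies. Each colony evolves as an independent contact process with kernel $\alpha1_E$. In addition, each infected site $x$ founds a new one-site colony at rate $2$, rooted at a site drawn from $b_n(x,\cdot)/2$. By transitivity, the law of the total population size does not depend on $n$.

Before its first recovery, each initial site and each new root founds a geometric number of colonies with mean $2$. The corresponding Galton–Watson process has extinction probability $1/2$. Hence the system started from $j$ sites dies out with probability at most $2^{-j}$.

Take $\vartheta=1/5$. Choose $M$ so large that every $(a_n,E)$ is $M$-controlled and $2^{-|A(o)|}<\eta/2$. Then choose $T\ge1/\varepsilon_0$ so that the branching system satisfies (1), with initial colony $\{o\}$ or $A(o)$ as appropriate. We regard $o$ as the root of the initial colony.

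Until two colonies occupy the same site, their union evolves as the $a_n$-contact process. We claim that the probability of such a collision by time $T$ tends to zero.

Given $s>0$, there is $K$, independent of $n$, such that the following holds with probability at least $1-s$: there are at most $K$ colonies up to time $T$, and each stays within $K$ steps of its root along $E$. On this event, a collision requires two of the first $K$ roots to be within undirected $E$-distance $2K$. Since $b_n\le1/n$, this has probability $O(1/n)$ for fixed $K$. The claim follows.

Thus (1) holds for $a_n$ when $n$ is large, and Theorem 4 gives $\theta(a_n)>0$. ∎
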